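# Chaotic orbits near a bifurcating slow manifold

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider slow-fast Hamiltonian systems with $1\frac12$ degrees of freedom in which a slowly rotating phase takes a normally elliptic slow manifold through a symmetric pitchfork bifurcation twice per period. We prove that, after almost every perturbation from a fixed family of arbitrarily $C^\infty$-small perturbations, most orbits near the slow manifold are chaotic. Let $\epsilon$ be the time scale separation and let $0<\alpha<1$. As $\epsilon\to0$ outside a very thin set, the proportion of initial conditions of action at most $\epsilon^\alpha$ that have a positive Lyapunov exponent tends to one. In particular, the metric entropy is positive. The perturbation is periodic in time and independent of $\epsilon$. The proof combines separatrix crossing asymptotics with a criterion that turns finite-time growth into a positive exponent and needs no information about the rest of the phase space.

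## 1. Introduction

This paper is about systems such as
$$\dot x=y,\qquad \dot y=x\sin u-2x^3,\qquad \dot u=\epsilon,\tag{1}$$
with $u\in S^1$ and $0<\epsilon\ll1$. For frozen $u$ with $\sin u<0$, the origin is a centre. For $\sin u>0$ it is a saddle with a figure-eight separatrix, and there are centres at $x=\pm(\frac12\sin u)^{1/2}$. The centres form a normally elliptic slow manifold with pitchfork bifurcations at $u=0$ and $u=\pi$. Nearby orbits cross the separatrix twice per period. We ask how a typical such orbit behaves over infinite time.

Without the bifurcation the answer is classical: invariant tori fill most of a neighbourhood of the slow manifold [1, 6]. With separatrix crossings, the adiabatic invariant jumps at each crossing [4, 10, 17], and computations show a chaotic sea. The rigorous results on measure, however, concern regular motion. For symmetric systems satisfying some generality conditions, the total area of the stability islands is bounded below independently of $\epsilon$ [11, 12].

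Kristiansen [9] studied the immediate vicinity of the bifurcating slow manifold, where the action is of order $\epsilon$. He found of order $\ln^2\epsilon^{-1}$ unstable periodic orbits within a distance $O(\epsilon^{1/3})$, and showed that stable ones are much rarer. This suggests that chaos prevails there. But periodic orbits have measure zero, and to our knowledge no set of positive area with positive Lyapunov exponents has been established in this class.

The difficulty is the one familiar from the standard map: expansion gained on one part of an orbit can be cancelled later. Blumenthal, Xue and Young [3] overcame it by adding fresh noise at every step. Berger and Turaev [2] produced positive entropy by a specially constructed perturbation. Recently OpenAI [13] proved positive metric entropy for the standard map at all large parameters, and Slijepčević [16] made this quantitative. Those two proofs start from nearly maximal expansion on most of the phase space. Here expansion is available only on a region of vanishing area, and orbits can leave it for a mixed region about which we know nothing.

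**Summary of main results.** For almost every member of an explicit family of small smooth perturbations, and for most small $\epsilon$, we show the following.

- (a) All but a vanishing fraction of the orbits that start near the slow manifold have a positive Lyapunov exponent.
- (b) The metric entropy exceeds every fixed positive power of $\epsilon$. The invariant curves of all stability islands, of all periods, fill a vanishing fraction of the neighbourhood.
- (c) On every invariant set, the mean Lyapunov exponent is determined in finite time, with an explicit error.

**Problem formulation.** Write $z=(x,y)$ and consider
$$H=H_0+W_\xi,\qquad H_0=\tfrac12y^2-\tfrac12f(u)x^2+\tfrac12x^4,\qquad \dot u=\epsilon.\tag{2}$$
Here $f\in C^\infty(S^1)$ is positive on $(0,\tau)$ and negative on $(\tau,2\pi)$, and $f'(0)>0>f'(\tau)$. Let $P$ be the return map to the section $u=u_0:=\pi+\tau/2$.

At large energy the frozen orbits of $H_0$ surround the origin, and their frequency increases with the action. Fix a disc $B$ about the origin, of radius at least one, that contains for every $u$ the orbits with actions in some fixed interval of this kind.

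To define $W_\xi$, put
$$\rho_j=e^{-j},\qquad r(j)=20+\ln\ln\ln j,\qquad \bar z=(|x|,|y|).$$
Let $\mathcal Z_j$ consist of the points of $\rho_j\mathbb Z^2$ that lie within distance one of $B$ and have both coordinates at least $3\rho_j$. Choose a smooth $\psi$ that equals $1$ on the unit disc and is supported in the disc of radius $2$. Choose a smooth $\chi\ge0$ with support in $(1,2)$ and integral $1$. Set
$$W_\xi=\sum_{j\ge j_0}\rho_j^{\,r(j)}\,\chi\Big(\frac{u-u_0}{\rho_j^3}\Big)\sum_{\zeta\in\mathcal Z_j}(\psi\, q_{j,\zeta})\Big(\frac{\bar z-\zeta}{\rho_j}\Big).\tag{3}$$
Each $q_{j,\zeta}$ is a polynomial of degree at most two without constant term. Its coefficients form a vector $\xi_{j,\zeta}\in[-1,1]^5$. Let $\mathbb P$ be the product of the uniform distributions of these vectors.

The $j$-th term of (3) is $O(\rho_j^{\,r(j)-3k})$ in $C^k$. Hence $W_\xi$ is smooth and tends to zero in $C^\infty$ as $j_0\to\infty$, uniformly in $\xi$. It is even in $x$ and in $y$, and flat on both axes. So (2) has the form considered in [9], with the same slow manifold as $H_0$, although time reversibility is lost. We fix any sufficiently large $j_0$.

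We use Arnold's theorem on perpetual adiabatic invariance [1, Ch. 6]. It says that, in a region of closed frozen orbits where the $u$-averaged frequency has nonzero derivative with respect to the action, there are invariant tori close to surfaces of constant action for all small $\epsilon$. The threshold depends on bounds for finitely many derivatives, so it is uniform in $\xi$. Therefore the compact invariant set
$$\mathcal D=\{z:\text{the solution through }(z,u_0)\text{ stays in }B\text{ for all time}\}$$
contains a fixed neighbourhood of the origin. The Lyapunov exponent $\lambda(z)=\lim n^{-1}\ln\|DP^n(z)\|$ exists almost everywhere on $\mathcal D$.

## 2. Main result

Put $L=\ln\epsilon^{-1}$ and $U_\alpha=\{x^2+y^2\le\epsilon^\alpha\}$. For a $P$-invariant Borel set $Z\subset\mathcal D$ let
$$\gamma_Z(n)=\frac1n\int_Z\ln\|DP^n\|\,dz.$$

**Main result.** *Fix $p>0$. For $\mathbb P$-almost every $\xi$ there is a set $\mathcal E\subset(0,1)$, with $|(0,\epsilon_0)\setminus\mathcal E|=O(\epsilon_0^p)$ as $\epsilon_0\to0$, such that the following holds for every $\alpha\in(0,1)$ as $\epsilon\to0$ in $\mathcal E$.*

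$1^\circ$ *Most orbits near the slow manifold are chaotic:*
$$\frac{|\{z\in U_\alpha:\lambda(z)>\epsilon\}|}{|U_\alpha|}\longrightarrow1.$$

$2^\circ$ *The entropy of $P$ with respect to normalized area on $\mathcal D$ is at least $\epsilon^\alpha$ for small $\epsilon$. Up to a fraction $o(1)$, the disc $U_\alpha$ is covered by ergodic components of positive area that are Bernoulli up to a finite period.*

$3^\circ$ *For small $\epsilon$, every invariant Borel set $Z\subset\mathcal D$ and every integer $R\ge L^{11}$,*
$$\gamma_Z(2^R)\ \ge\ \int_Z\lambda\,dz\ \ge\ (1-CR^{-1/10})\,\gamma_Z(2^R)-e^{-R^{1/10}/2}.$$

**Remark 1.** The coefficients $\xi$ are chosen once. The resulting system is deterministic, and the same Hamiltonian serves for all $\epsilon$.

**Remark 2.** An action $\epsilon^\alpha$ corresponds to a distance of order $\epsilon^{\alpha/3}$ from the slow manifold near the bifurcation. As $\alpha\to1$ we approach the scale of [9]. Since $\alpha$ may also be arbitrarily small, the chaotic set has area $\epsilon^{o(1)}$. The exponent vanishes on KAM curves, so $1^\circ$ gives the statement about islands in (b).

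**Remark 3.** We do not prove the result for the single value $\xi=0$, and hence not for (1) itself. The required smallness of $\epsilon$ is extreme.

**Outline.** Section 3 factors $DP$ near the slow manifold into shears. This gives expansion for slightly fewer than $L$ periods.

Section 4 shows that expansion is unlikely to cancel across a point of the orbit that is isolated from all its other points. The reason is that some coefficient of (3) then acts only once. The main problem is to find isolated points on very long orbit segments. Section 5 does this by letting the two ends of an expanding stretch protect each other in turn, doubling the time window at each turn. Section 6 concludes.

Several ingredients have precedents. Perturbing along recurrent orbits within a cube of coefficients is the method of Kaloshin and Hunt [8]. Multiscale random series are used for quasi-periodic operators in [5]. Viewing derivative growth as a hyperbolic distance and comparing it across scales comes from [13, 16], and Lemma 6 is an argument of Pliss type [15]. No theorem of [13, 16] is used.

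**Notation.** Constants $C$ do not depend on $\epsilon$, $\xi$ or the orbit, and $\epsilon$ is always sufficiently small. We write $O^*(a)$ for a quantity bounded by $CL^Ca$.

## 3. The return map near the slow manifold

In this section we identify $z$ with $-z$. For a closed frozen orbit of $H_0$ with energy $h$, let $I$ be the area of the part of its interior in $\{x\ge0\}$. For orbits in a well we use the right-hand well. Then $T=\partial_hI$ is the time between successive maxima of $|x|$. Let $\omega=1/T$, let $\phi$ mod $1$ be the conjugate angle vanishing at these maxima, and put $J=I/\epsilon$.

Fix $0<\alpha_1<\alpha_2<1$. For $\epsilon^{\alpha_2}\le\iota\le\epsilon^{\alpha_1}$ put
$$\Pi_\iota=\{\iota\le I\le2\iota,\ u=u_0\},\qquad \mu=\epsilon/\iota,\qquad\sigma=\iota^{2/3}.$$
Both $\mu$ and $\sigma$ lie between fixed positive powers of $\epsilon$. Define the matrices
$$\mathsf T(\gamma)=\begin{pmatrix}1&0\\ \gamma&1\end{pmatrix},\qquad \mathsf K(k)=\begin{pmatrix}1&k\\0&1\end{pmatrix}.$$

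The next proposition is a differentiated form of the known crossing formulas [4, 10, 12]. We prove it because we need uniformity in the small action.

**Proposition 1.** *There is $c_0\in(0,\frac12)$ such that the following holds for all $\xi$. There are functions $\eta_1,\eta_2$ on $\Pi_\iota$ with values in $[-\mu^{1/2},1]$, where $\eta_2$ is defined when $\eta_1\in[\mu^{c_0},1-\mu^{c_0}]$, such that*
$$|\{\eta_i\in E\}|\le C\iota|E|\quad\text{for every Borel set }E.\tag{4}$$
*Call $z$ $\kappa$-regular if $\eta_1,\eta_2\in[\kappa,1-\kappa]$. If $z$ is $\mu^{c_0}$-regular, then:*

*(i) $|I(Pz)-I(z)|\le\mu^{c_0}\iota$, and the derivative of the flow between any two instants of the period is at most $\epsilon^{-C}$.*

*(ii) In a frame that depends only on the base point and is uniformly equivalent to $(dJ,d\phi)$,*
$$DP=\mathsf T(\gamma_3)\mathsf K(k_2)\mathsf T(\gamma_2)\mathsf K(k_1)\mathsf T(\gamma_1)+O(\mu^{c_0}),$$
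*where $\gamma_1,-\gamma_2,\gamma_3\asymp L$ and $|k_i|\asymp|\cot\pi\eta_i|$.*

### 3.1 Blowup

Near $u=0$ put $x=\sigma^{1/2}\hat x$, $y=\sigma\hat y$, $u=\sigma s$, and multiply time by $\sigma^{1/2}$. Near $u=\tau$ use $u=\tau+\sigma s$. Dropping the hats, we obtain
$$\ddot x=F(s)x-2x^3,\qquad\dot s=\mu,\qquad F=f/\sigma.\tag{5}$$
The derivatives of $F$ are bounded uniformly in $\sigma$. Areas are divided by $\iota$, so the scaled action is of order one and $J=I/\mu$.

A separatrix lobe has area $\frac23F^{3/2}$. Our orbits therefore meet the separatrix $h=0$ where $F$ and $|F'|$ are of order one. Put $\nu=\sqrt F$ and $\Theta=\nu F'$. For $\mu^2\le|h|\ll1$, the classical expansions of the complete elliptic integrals give
$$\begin{gathered}T=\nu^{-1}\ln|h|^{-1}+T_0(s)+O(|h|L),\qquad \partial_hT=-(\nu h)^{-1}+O(L),\qquad\partial_sT=O(L),\\ \partial_sI=\Theta+O(|h|L),\qquad\partial_s^2I=O(1).\end{gathered}\tag{6}$$
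The function $T_0$ is the same for both signs of $h$.

### 3.2 Averaging

Let $\beta>0$ be a small constant. We first work in the original variables, outside the band around the separatrix where the scaled energy is less than $\mu^{2\beta}$ in modulus. This part of a period consists of three arcs: outside the separatrix, inside it, and outside again.

Put $v=|f(u)|+\sigma$ and $\vartheta=\mu(\sigma/v)^{3/4}$. Write $A\preceq A'$ if $A$ and its derivatives by $I\partial_I$, $\partial_\phi$ and $v\partial_u$, up to a fixed order, are $O(\mu^{-C\beta}A')$. The factor $\mu^{-C\beta}$ will be needed only near the separatrix.

**Lemma 1.** *For $\beta$ small there are canonical coordinates with $\tilde I-I\preceq I\vartheta$ and $\tilde\phi-\phi\preceq\vartheta$ that have the following properties. Along any part of an arc, $\tilde J=\tilde I/\epsilon$ changes by $O(\mu^{1/2})$, and the derivative of the flow in the frame $(d\tilde J,d\tilde\phi)$ is*
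$$\mathsf T\Big(\int\partial_I\omega\,du\Big)+O(\mu^{1/2}).$$
*Over the three arcs the integral is of order $L$, with signs $+,-,+$.*

*Proof.* In the variables $x/v^{1/2}$, $y/v$, the frozen systems form a compact family, and the action is $\hat I=I/v^{3/2}\le C$.

If $\hat I$ is small, the orbit surrounds a nondegenerate centre, and the action-angle map is smooth in $(\hat I^{1/2},\phi)$. Otherwise $v\asymp\sigma$ and the scaled period is $O(1+\beta\ln\mu^{-1})$. Gronwall's inequality then bounds the derivatives of the action-angle map by $C\mu^{-C\beta}$.

In action-angle variables $H_0$ becomes $h(I,u)+\epsilon H_1$, where $\partial_\phi H_1=-\partial_uI$ and the last derivative is taken at fixed $z$. The symmetry $y\mapsto-y$ allows $H_1$ to be taken odd in $\phi$, so its mean is zero. The preceding bounds give
$$\omega^{\pm1}\preceq v^{\pm1/2},\qquad \epsilon H_1\preceq \epsilon v^{1/2}\hat I^{1/2}\asymp Iv^{1/2}\vartheta.$$
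Moreover $\epsilon/(v\omega)\preceq\vartheta$. Thus each standard averaging step gains a factor $\vartheta$. After two steps the Hamiltonian is
$$h+h_2(\tilde I,u)+h_3(\tilde I,\tilde\phi,u),\qquad h_2\preceq Iv^{1/2}\vartheta^2,\quad h_3\preceq Iv^{1/2}\vartheta^3.$$
The term $W_\xi$ is absorbed in $h_3$. It is flat at the origin, uniformly in $\xi$, and it acts only near $u_0$, where $|z|\le C\epsilon^{\alpha_1/2}$.

The contributions of $h_2$ and $h_3$ to $d\tilde J/dt$, and to the variational equations in $(d\tilde J,d\tilde\phi)$, are $O(\mu^{-C\beta}v^{1/2}\vartheta^2)$. We have
$$\int v^{1/2}\vartheta^2\,dt=\mu\int\frac{du}{v}=O(\mu L).$$
The remaining variational equation is a shear with rate $\epsilon\,\partial_I\omega$.

For small $\hat I$, the first Birkhoff coefficient gives $\partial_I\omega=\pm c_\pm|f|^{-1}(1+O(\hat I))$ with $c_\pm>0$. The sign is $+$ at the origin and $-$ in the wells. This part contributes $\pm c\ln\sigma^{-1}+O(1)$ to the integral, with $c>0$.

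The part $v\asymp\sigma$ contributes $O(1)$. Indeed, near the separatrix (6) gives $|\partial_I\omega|\le C|h|^{-1}T^{-3}$ and $|ds|\le CT|dh|$ at constant action, and $\int dh/(|h|\ln^2|h|)$ converges.

So the main shear has norm $O(L)$ throughout. Variation of constants finishes the proof. ∎

### 3.3 Passage through the separatrix

We return to (5) and put $k=h/\mu$. Let $\Sigma$ be the section where $x^2$ has its minimum near the saddle. Thus $x=0$ on $\Sigma$ if $h>0$, and $y=0$ if $h<0$. Let $\Sigma'=\{y=0,\ x^2>F/2\}$. We use coordinates $(k,t)$ on both sections.

**Lemma 2.** *Let $\mu^2\le|h|\le\mu^{\beta/2}$. The solution through $(k,t)\in\Sigma$ has its next and previous intersections with $\Sigma'$ at*
$$k^\pm=k\mp\tfrac12\partial_sI(h,s)+O^*(\mu),\qquad t^\pm=t\pm\tfrac12T(h,s)+O^*(\mu).$$
*The errors remain $O^*(\mu)$ after applying $h\partial_h$ or $\partial_s$.*

The proof is in Appendix A.

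*Proof of Proposition 1.* By Lemma 1 the orbit reaches the range of Lemma 2. With $t^-$ prescribed, $k^-$ is continuous in $k$ for either sign of $k$. By the intermediate value theorem, Lemma 2 therefore describes the next loop of every point $(k',t')\in\Sigma'$ in this range with $|k'-\Theta/2|\ge\mu^{1/2}$. Each loop lowers $k'/\Theta$ by $1+O^*(\mu+|h|)$.

At the first arrival on $\Sigma'$ with $k'/\Theta\le\frac32$, define $\eta=k'/\Theta-\frac12$. The flow carries area to the measure $dh\,dt$ on $\Sigma'$. The arrivals take place in a time interval of length $O(1/\mu)$, and $dh=\mu\Theta\,d\eta$ at fixed time. This proves (4).

Suppose $\eta\in[\kappa,1-\kappa]$ with $\kappa=\mu^{\beta/100}$. Give the next loop the number $0$, evaluate $\Theta$ and $\nu$ there, and put $N=\lfloor\mu^{\beta-1}\rfloor$. Summing the increments from Lemma 2, the values of $k$ on $\Sigma$ are
$$k^{(n)}=\Theta(\eta-n)+O^*(\mu(1+n^2))=\Theta(\eta-n)\big(1+O^*(\mu^\beta)\big),\qquad|n|\le N.$$
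During these loops $s$ changes by $O^*(\mu^\beta)$.

By Lemma 2 and (6), the derivative of loop $n$, as a map of $\Sigma'$ in the frame $(dk,dt)$, is
$$\mathsf T\big(-1/(\nu(s_n)k^{(n)})\big)+O^*(\mu\kappa^{-3}).$$
All partial products of these shears are $O(L/\kappa)$. Since $\sum_{|n|\le N}(\eta-n)^{-1}=\pi\cot\pi\eta+O(1/N)$, the derivative of the whole passage is
$$\mathsf T\Big(-\frac{\pi\cot\pi\eta}{\nu\Theta}\Big)+O(\mu^{\beta/2}).\tag{7}$$

At both ends $|h|\asymp\mu^\beta$, so Lemma 1 applies there. By (6), the two values of $T$ differ by $O^*(\mu^\beta)$. A variation $(dk,dt)$ on $\Sigma'$ corresponds to the following variation at fixed time, up to a matrix error $O^*(\mu^\beta)$:
$$d\tilde J=T\,dk+\Theta\,dt,\qquad d\tilde\phi=-dt/T.$$
Thus $dk/\Theta=d\tilde\phi+d\tilde J/(T\Theta)$. In the frame $(d\tilde J,d\tilde\phi)$, formula (7) becomes
$$\mathsf T\Big(-\frac1{T\Theta}\Big)\,\mathsf K\Big(-\frac{\pi\Theta}{\nu}\cot\pi\eta\Big)\,\mathsf T\Big(\frac1{T\Theta}\Big)+O^*(\mu^{\beta/2}).$$
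The same computation applies to the second crossing, where $\Theta<0$. Absorbing the bounded outer shears into those of Lemma 1 gives (ii), with $c_0=\beta/100$. At $u_0$ the frame is equivalent to $(dJ,d\phi)$, because $J\vartheta=O(1)$.

The scaled action changes by $O^*(\mu^\beta)$ in each passage. The partial products above, the flow within one loop, and the coordinate changes are all bounded by powers of $\epsilon^{-1}$. This gives (i). ∎

## 4. Typical orbit segments

### 4.1 Growth and bridges

From now on time is measured in periods. For real $t$, let $z_t$ be the position at phase $u_0+2\pi t$ of an orbit starting in $\mathcal D$. Let $M_{s,t}$ be the derivative of the flow from $s$ to $t$.

We use the Riemannian metric proportional to
$$|v|^2+\epsilon^{-2}|z|^2\big(\nabla H_0(z,u_0)\cdot v\big)^2$$
whose area form is $dx\wedge dy$. On $B$ it is within a factor $\epsilon^{-C}$ of the Euclidean metric. It changes by at most a factor $2$ over distances $\epsilon^5$, and it is invariant under the four maps $(\pm x,\pm y)$. On $\{\iota/4\le I\le8\iota\}$ it is comparable to a constant multiple of $dJ^2+d\phi^2$.

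Define the *growth* $g(s,t)=\ln\|M_{s,t}\|$ in this metric. Using the Euclidean norm instead changes $g$ by $O(L)$. Since $\det M_{s,t}=1$, the number $2g(s,t)$ is a distance in the hyperbolic plane, namely between the conformal structures at $z_s$ and $z_t$ pulled back to $z_0$. In particular $g$ is nonnegative and symmetric and satisfies the triangle inequality.

We consider segments $[0,n]$ and put $\ell_0=C_*\ln(n/\epsilon)$, where $C_*$ is a large constant depending on $p$.

An ordered pair of times $(s,t)$ is an *$\ell$-bridge* if
$$2g(s,t_1)+g(t_1,t_2)-g(s,t_2)\le g(s,t)+\ell\tag{8}$$
for all real $t_1,t_2$ such that $s,t_1,t_2,t$ is a monotone sequence. Both $s<t$ and $s>t$ are allowed.

**Lemma 3.** *Let $\ell\ge\ell_0$, let $(s,t)$ be a $1.1\ell$-bridge with $|t-s|\le n+1$, and put $\delta=e^{-g(s,t)-3\ell}$. If $|w-z_s|\le\delta$ and $t'$ lies between $s$ and $t$, then the derivative of the flow from $s$ to $t'$ at $w$ differs from $M_{s,t'}$ by at most $e^{g(s,t')-\ell}$ in the Euclidean norm.*

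*Proof.* Suppose the estimate holds on the whole disc up to time $t_2$. At an earlier time $t_1$, the derivative at $w$ is then at most $\epsilon^{-C}e^{g(s,t_1)}$. The two orbits are at distance at most $\delta\epsilon^{-C}e^{g(s,t_1)}$, which is less than one by (8) with $t_2=t_1$.

By variation of constants and (8), the difference of the derivatives at $t_2$ is at most
$$n\epsilon^{-C}\delta\max_{t_1}e^{g(t_1,t_2)+2g(s,t_1)}\le n\epsilon^{-C}e^{g(s,t_2)-1.9\ell}.$$
This is less than half the claimed bound. The lemma follows by continuity. ∎

**Lemma 4.** *Let $\Psi:\mathbb R^2\to\mathbb R^2$ be $C^1$, let $\ell$ be large, and let $E$ be a Borel subset of a disc of radius $A$. Suppose that for each $w\in E$ there is $G\ge1/A$ such that*
$$|\Psi(w)|\le e^{-5\ell},\qquad\|D\Psi(w)\|\ge Ge^{-\ell/2},$$
*and $\|D\Psi(w')-D\Psi(w)\|\le2Ge^{-\ell}$ whenever $|w'-w|\le e^{-3\ell}/G$. Then $|E|\le CA^2e^{-\ell}$.*

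*Proof.* Split $E$ into four parts according to the largest entry of $D\Psi$, and slice each part by lines in the corresponding coordinate direction. Consider the interval of radius $e^{-3\ell}/G$ about a point $w$ of the slice. On it, one component of $\Psi$ is monotone, with derivative at least $\frac14Ge^{-\ell/2}$ in modulus. So $E$ occupies a proportion at most $Ce^{-\ell}$ of this interval. Vitali's covering lemma and Fubini's theorem give the claim. ∎

### 4.2 The effect of one coefficient vector

Call the interval $1\le(u-u_0)/\rho_j^3\le2$ *stage $j$*, and let $K_j$ be the flow map across it. Different stages are disjoint. For $j\ge\ell_0$, an orbit moves by much less than $\rho_j$ between the section and the end of stage $j$. Put $A_j=\rho_j^{\,r(j)+2}/\epsilon$.

**Lemma 5.** *Let $j\ge\ell_0$, and let $w\in B$ be at distance at least $4\rho_j$ from the axes. Let $\zeta\in\mathcal Z_j$ be nearest to $\bar w$. Fix all coefficients except $\xi_{j,\zeta}$. Then $K_j(w)$ is distributed in a disc of radius $CA_j$ with density at most $CA_j^{-2}$. The same holds for $K_j^{-1}(w)$. The pair $(K_j(w),DK_j(w))\in\mathbb R^2\times SL_2$ has density at most $CA_j^{-5}$.*

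*Proof.* By reflection we may assume $w=\bar w$. Use the variable $Z=(z-\zeta)/\rho_j$, and rescale the stage to unit length. The vector field is then $O(\rho_j)$ in $C^3$. The orbit stays in $|Z|<0.9$, where $\psi=1$. There the part of the field that depends on $\xi_{j,\zeta}$ is $(A_j/\rho_j)\chi\,\mathbb J\nabla q_{j,\zeta}$, with $\mathbb J$ the symplectic matrix.

Consider the map
$$\xi_{j,\zeta}\mapsto\Big(\frac{K_j(w)-w}{A_j},\ \frac{\rho_j}{A_j}\log DK_j(w)\Big)\in\mathbb R^2\times sl_2.$$
By the variational equations, its derivative is within $O(\rho_j)$ of the linear map $q\mapsto(\mathbb J\nabla q(Z),\mathbb J\nabla^2q)$. This linear map is invertible, with bounded inverse. So our map is bi-Lipschitz on the cube, which proves the density bounds. For $K_j^{-1}$, reverse time. ∎

### 4.3 Four rules

Put $d(z,z')=|\bar z-\bar z'|$ and $j^*=\lceil10r(j)j\rceil$. An integer time $s$ is *$j$-isolated* in a set of times if $d(z_s,z_c)>10\rho_j$ for every other integer $c$ in that set.

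The segment $[0,n]$ of an orbit is *typical* if two conditions hold. First, none of $z_0,\dots,z_n$ is within $5e^{-\ell_0}$ of an axis. Second, the following rules hold for all integers $j,\ell\ge\ell_0$ and all integer times in $[0,n]$.

- **(R1)** If $s<t$ and $d(z_s,z_t)\le40\rho_{j^*}$, then $d(z_s,z_c)\le10\rho_j$ for some $c$ with $s<c<t$.
- **(R2)** If $s\in[a,b)$ is $j$-isolated in $[a,b)$, then $g(a,b)\ge g(a,s)+g(s,b)-j^*$.
- **(R3)** If $a\le c<t$, the pair $(a,t)$ is an $\ell$-bridge, and $g(a,c)\le g(a,t)-5$, then $d(z_c,z_t)>\rho_{5\ell}$.
- **(R4)** Let $s$ lie strictly between $c$ and $t$ and be $j$-isolated in the interval between them. If $(s,t)$ is an $\ell$-bridge with $g(s,t)\ge j^*$, then $d(z_c,z_t)>\rho_{5\ell}$.

Call $\xi$ *admissible* for $\epsilon$ if, for every $n\ge1$, the points of $\mathcal D$ whose segment $[0,n]$ is not typical have area at most $(\epsilon/n)^{10}$.

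**Proposition 2.** *If $C_*$ is large, then $\xi$ is admissible for $\epsilon$ with probability at least $1-\epsilon^{p+1}$.*

*Proof.* We estimate each failure in the product of area and $\mathbb P$. The flow preserves area for every $\xi$. We may therefore integrate over the position at any chosen instant, and that position is independent of $\xi$. The condition on the axes fails on a set of measure at most $Cne^{-\ell_0}$. We now assume it holds.

For (R1), (R2) and (R4), let $w$ and $w'=K_j(w)$ be the positions at the beginning and end of the stage $j$ that follows time $s$. Condition on $w$ and on all coefficients except $\xi_{j,\zeta}$, where $\zeta$ is nearest to $\bar w$.

On each failure event, no other pass in the relevant time interval meets the support of this term of (3). Hence the orbit before the stage is the orbit of $w$, and the orbit after it is the orbit of $w'$, *for the system with $\xi_{j,\zeta}=0$*. The same holds for the derivatives. This auxiliary system is fixed by the conditioning.

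*(R1).* The point $z_s$ is fixed, and $z_t$ is the image of $w'$ under a fixed area-preserving map. Failure confines $w'$ to a fixed set of area $C\rho_{j^*}^2$. By Lemma 5 its probability is at most $CA_j^{-2}\rho_{j^*}^2\le C\rho_j$.

*(R2).* We have $M_{a,b}=M^+(w')\,DK_j(w)\,M^-(w)$, with fixed functions $M^\pm$. By the singular value decomposition, there are unit vectors $e(w)$ and $e'(w')$ with
$$\|M_{a,b}\|\ge\|M^+\|\,\|M^-\|\,|\langle DK_je,e'\rangle|$$
in the Euclidean norm. The matrices near the identity for which the last factor is below $A_j^6$ have measure $O(A_j^6)$. By Lemma 5, this event has probability at most $CA_j\le C\rho_j$. Outside it, the loss of growth is at most $6\ln A_j^{-1}+O(L)\le j^*$.

*(R3).* Fix $\xi$ and one of the four reflections $\varsigma$. Regard $\Psi=z_t-\varsigma z_c$ as a function of $z_a\in B$. Where $|\Psi|\le\rho_{5\ell}$, the metrics at $z_t$ and $\varsigma z_c$ agree within a factor $2$. Thus $g(a,c)\le g(a,t)-5$ implies that $D\Psi$ has norm at least $\frac12e^{g(a,t)}$ in our metric. Lemmas 3 and 4, with $G=e^{g(a,t)}$, bound the failure set by $Ce^{-\ell}$.

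*(R4).* Suppose first that $c<s<t$. Then $z_c$ is fixed by the conditioning. On the failure event, the orbit of $w'$ in the auxiliary system is a $1.1\ell$-bridge up to time $t$. Its growth is at least $j^*-O(L)\ge\ln A_j^{-1}$.

Apply Lemmas 3 and 4 to $\Psi(w')=z_t-\varsigma z_c$, on the disc of radius $CA_j$ given by Lemma 5. The conditional probability of failure is at most $CA_j^{-2}\cdot A_j^2e^{-\ell}$. If $t<s<c$, condition on $w'$ instead and use $w=K_j^{-1}(w')$.

In (R4) only $j\le Cn/\epsilon$ can occur, since $g(s,t)\le Cn/\epsilon$. Summing over all indices, the expected area of the nontypical set is at most $Cn^4\epsilon^{-1}e^{-\ell_0}$. Markov's inequality and a sum over $n$ finish the proof. ∎

## 5. From short to long times

This section is deterministic. It concerns one typical segment $[0,n]$.

Fix an integer $\ell\ge\ell_0$. Call a set of integer times *separated* if the corresponding points are at mutual $d$-distance greater than $\rho_{5\ell}$.

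A *link* is a pair of separated sets $S^-,S^+$, with $S^-$ preceding $S^+$, such that $(s,t)$ and $(t,s)$ are $\ell$-bridges for all $s\in S^-$ and $t\in S^+$. Its *size* is the smaller of the two cardinalities. Its *gain* is the minimum of $g(s,t)$ over these pairs.

### 5.1 Links in intervals with little cancellation

**Lemma 6.** *Let $[a,b]$ consist of $Q$ blocks with integer endpoints. Suppose that $g(t,t+1)\le\Lambda$ for integer $t$, where $\Lambda\ge1$. Suppose also that $g\le\Delta$ on pairs of real times in one block, where $\Delta\ge\max(\Lambda,\ln Q,\ell_0)$. Let $X$ be the sum of the growths of the blocks, and let $0<\theta<1/100$. If*
$$g(a,b)\ge(1-\theta/2)X\qquad\text{and}\qquad\theta X\ge C\Delta,$$
*then $[a,b)$ contains a link with $\ell=\lceil C\Delta\rceil$, size at least $\theta X/(24\Lambda)$, and gain at least $(1-15\theta)X$.*

*Proof.* Spread the growth of each block uniformly over that block, and let $X(t_1,t_2)$ be the resulting mass between $t_1$ and $t_2$. Then $g\le X(\cdot,\cdot)+O(\Delta)$.

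*A criterion for bridges.* Suppose that, for all $t_1$ between $s$ and $t$,
$$g(s,t)-g(s,t_1)\ge\tfrac12X(t_1,t)-O(\Delta).\tag{9}$$
Then $(s,t)$ is an $O(\Delta)$-bridge. To see this, insert (9) in the left side of (8), together with
$$g(t_1,t_2)\le X(t_1,t_2)+O(\Delta),\qquad g(s,t_2)\ge g(s,t)-X(t_2,t)-O(\Delta).$$

*A tree inequality.* Put $\varphi(t)=g(a,t)$. In the hyperbolic plane, the Gromov product of the ends of a chain with $k$ steps is at least the smallest Gromov product of consecutive points, minus $O(1+\ln k)$. This follows by bisection from the hyperbolicity inequality [7]. Apply it to the chain through the block endpoints, with base point $a$. It gives
$$g(t_1,t_2)\le\varphi(t_1)+\varphi(t_2)-2\min_{[t_1,t_2]}\varphi+O(\Delta).\tag{10}$$

*Choice of the times.* Put $Y(t)=\varphi(t)-\frac34X(a,t)$. Then $Y(a)=0$ and $Y(b)\ge(\frac14-\frac\theta2)X$. The function $Y$ oscillates by at most $2\Delta$ in a block, and it increases by at most $\Lambda$ in one integer step.

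Across a block with growth $x_i$, the decrease of $Y$ is at most $x_i$ minus the increment of $\varphi$. These nonnegative numbers sum to $X-g(a,b)\le\theta X/2$. Call a level $y$ *good* if no block begins with $Y\ge y-2\Delta$ and ends with $Y<y-2\Delta$. The other levels have total measure at most $\theta X/2$.

For a good $y\in(0,Y(b))$, let $t$ be the first integer time with $Y(t)\ge y$. Then $Y(t)\le y+\Lambda$. Moreover $Y\le Y(t)+O(\Delta)$ before $t$, and $Y\ge Y(t)-O(\Delta)$ after $t$. Equivalently,
$$\varphi(t_2)-\varphi(t_1)\ge\tfrac34X(t_1,t_2)-O(\Delta)\quad\text{if }t_1\le t_2\text{ and }t\in\{t_1,t_2\}.\tag{11}$$

Choose maximal $(\Lambda+5)$-separated sets of good levels in $(0,\theta X)$ and in $(Y(b)-2\theta X,\,Y(b)-\theta X)$. Each has at least $\theta X/(24\Lambda)$ elements. Let $S^-$ and $S^+$ be the corresponding times. They lie in $[a,b)$.

*Separation.* By (11) and (9), the pair $(a,t)$ is a bridge for every chosen $t$. For chosen times $c<t$ we have $\varphi(t)-\varphi(c)\ge Y(t)-Y(c)\ge5$. So (R3) shows that both sets are separated.

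*The two bridges.* Let $s\in S^-$, $t\in S^+$ and $t_1\in[s,t]$. We have $g(s,t)\ge\varphi(t)-\varphi(s)$. By (10) and (11) at $s$,
$$g(s,t_1)\le\varphi(t_1)-\varphi(s)+O(\Delta).$$
Combined with (11) at $t$, this gives (9) for $(s,t)$.

Next, (11) at $s$ gives $\min_{[t_1,t]}\varphi\ge\varphi(s)+\frac34X(s,t_1)-O(\Delta)$. Also $\varphi(t_1)\le\varphi(s)+X(s,t_1)+O(\Delta)$. Hence (10) yields
$$g(t_1,t)\le\varphi(t)-\varphi(s)-\tfrac12X(s,t_1)+O(\Delta).$$
This is (9) for $(t,s)$.

*The gain.* Finally,
$$g(s,t)\ge Y(t)-Y(s)+\tfrac34X(s,t)\ge Y(t)-Y(s)+\tfrac34g(s,t)-O(\Delta).$$
Thus $g(s,t)\ge4(Y(t)-Y(s))-O(\Delta)\ge(1-15\theta)X$. ∎

### 5.2 Isolated points

Let $j^{(k)}$ denote the $k$-th iterate of $j\mapsto j^*$.

**Lemma 7.** *Let $j\ge\ell_0$, and let $s$ belong to an interval of times. Suppose that at most $2^k$ integers $c$ in this interval satisfy $d(z_c,z_s)\le20\rho_j$. Then $s$ is $j^{(k)}$-isolated in the interval.*

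*Proof.* Let $\mathcal V_i$ be the set of times $c$ in the interval with $d(z_c,z_s)\le20\rho_{j^{(i)}}$. By (R1), an element of $\mathcal V_i$ lies strictly between any two consecutive elements of $\mathcal V_{i+1}$. Hence $\#\mathcal V_{i+1}-1\le\frac12(\#\mathcal V_i-1)$, and so $\mathcal V_k=\{s\}$. ∎

The next lemma is the central step. Its loss is only linear in the number of doublings of the time window.

**Lemma 8.** *Divide $[0,n)$ into $2^{K}$ equal intervals with integer endpoints, where $K\ge1$. Suppose that some of them contain one link each. Assume all these links have the same $\ell$, size at least $N$, and gain at least $j^{(k+1)}$, where $j=6\ell$. Suppose that at most $V$ integers $c\in[0,n)$ have $z_c$ within $d$-distance $20\rho_j$ of a point of a link. Then, after discarding at most $2(K+1)V/(2^kN)$ links,*
$$g(0,n)\ge\sum_{\text{remaining links}}\big(\text{gain}-2j^{(k+1)}\big).$$

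*Proof.* A *window of order $i$* is a dyadic union of $2^i$ of the intervals. We maintain the following property. In each window of order $i$, the union of the sets $S^+$ of the remaining links is separated if $i$ is even, and the union of the sets $S^-$ is separated if $i$ is odd. For $i=0$ this holds by definition.

Suppose $i$ is even, and consider a window of order $i+1$. Each of its halves contains a separated union of sets $S^+$. Since $40\rho_j<\rho_{5\ell}$, any point $z_c$ is within $20\rho_j$ of at most two points of these two unions.

Call $t\in S^+$ *crowded* if more than $2^k$ times $c$ in the window have $d(z_c,z_t)\le20\rho_j$. Over all windows of order $i+1$ there are at most $2V/2^k$ crowded times. Discard the links in which all of $S^+$ is crowded. There are at most $2V/(2^kN)$ of them.

By Lemma 7, every remaining link has a time $t\in S^+$ that is $j^{(k)}$-isolated in its window. Apply (R4) to the bridge $(t,s)$, for each $s\in S^-$ of that link. It gives $d(z_s,z_c)>\rho_{5\ell}$ for every $c>t$ in the window. In particular, $S^-$ is separated from the sets $S^-$ of all later links in the window. This is the required property for $i+1$. For odd $i$, exchange the signs and reverse time.

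After $K$ steps, every remaining link has a time in one of its two sets that is $j^{(k)}$-isolated in $[0,n)$. The union of the sets of the other sign is separated. One more discarding step, in the same window, gives an isolated time in the other set as well.

Now apply (R2) successively at all these isolated times, and drop the nonnegative growth between links. ∎

### 5.3 Persistence of growth

**Proposition 3.** *Let $m_0\le L$ be a power of two, and let $1\le\Lambda\le\epsilon^{-2}$ with $\Lambda m_0\ge L$. Let $R,K$ be integers with*
$$R\ge\tfrac14\ln\ln L,\qquad 1\le K\le2^{R^{1/5}},$$
*and put $n'=2^Rm_0$ and $n=2^Kn'$. Divide a typical segment $[0,n]$ into intervals of length $n'$, and mark some of them.*

*On the marked intervals, suppose that $g(t,t+1)\le\Lambda$ for integer $t$, and that $g\le C\Lambda m_0$ within each period. Let $G$ be the sum of the growths of the marked intervals. Suppose that at most $V$ integers $c\in[0,n)$ satisfy $d(z_c,z_s)\le\epsilon^5$ for some integer $s$ in a marked interval. Then*
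$$g(0,n)\ge(1-20R^{-1/10})\,G-\Lambda Ve^{-R^{1/10}}.\tag{12}$$

*Proof.* Note that $R\to\infty$ as $\epsilon\to0$. Put
$$\theta=R^{-1/10},\qquad\Gamma=e^{R^{1/10}},\qquad Q=2^{\lfloor R^{1/2}\rfloor},\qquad k=\lceil R^{1/4}\rceil.$$
We may assume $\Lambda V\le\Gamma G$, since otherwise (12) is trivial.

For a power of two $m\le n'$, let $X_m$ be the sum of the growths of the $m$-blocks in the marked intervals. It is nonincreasing in $m$, and $G\le X_m\le\Lambda V\le\Gamma G$. The range from $2^{R/2}m_0$ to $n'$ contains at least $R^{1/2}/3$ consecutive ranges $[m,mQ]$. For one of them,
$$X_m-X_{mQ}\le3\theta^4X_m.$$

Fix this $m$, and divide the marked intervals into pieces of length $mQ$. For each piece let $X$ be the sum of its $m$-block growths.

- The pieces with growth below $(1-\theta/2)X$ carry at most $6\theta^3X_m$ of the total.
- The pieces with $X<X_{\min}:=\theta\Lambda mQ/\Gamma$ carry at most $\theta\Lambda V/\Gamma\le\theta G$.

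So the other pieces carry at least $(1-2\theta)G$.

Apply Lemma 6 to these pieces with $\Delta=C\Lambda m$. Its hypotheses hold, because $\Lambda m\ge2^{R/2}L\gg\ell_0$ and $X_{\min}\ge Q^{2/3}\Delta$. We obtain links with a common $\ell=O(\Lambda m)$, size at least $N=\theta^2mQ/(24\Gamma)$, and gain at least $(1-15\theta)X$.

For levels $j\le\Lambda n'$ we have $r(j)\le20+\ln\ln(3L+R)\le CR$. Starting from $j=6\ell$, we therefore get
$$j^{(k+1)}\le6\ell(CR)^{k+1}\le\ell Q^{1/3}\le\theta X_{\min}.$$

Lemma 8 now applies, with at most $K+R$ doublings. Every piece has $X\le\Lambda mQ$. So the discarded links account for at most
$$\frac{2(K+R+1)V}{2^kN}\,\Lambda mQ\le\frac{C(K+R)\Gamma^2}{2^k\theta^2}\,G\le\theta G.$$
Each remaining link contributes at least $(1-17\theta)X$. Hence $g(0,n)\ge(1-17\theta)(1-3\theta)G$, which proves (12). ∎

## 6. Proof of the main result

Let $\mathcal E$ be the set of $\epsilon$ for which $\xi$ is admissible. By Proposition 2 and Fubini's theorem, the expected measure of $(0,2^{-i})\setminus\mathcal E$ is at most $2^{-i(p+2)}$. Markov's inequality and the Borel–Cantelli lemma give the stated bound on $\mathcal E$ for almost every $\xi$.

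From now on $\epsilon\in\mathcal E$. We first define $\gamma_Z$ using $g$. This changes $\gamma_Z(n)$ by $O(L/n)$, which is negligible below.

### 6.1 Part $3^\circ$

Apply Proposition 3 with $m_0=1$, $\Lambda=C/\epsilon$, $K=R$ and $V=n$, marking all intervals. Integrate (12) over $Z$ and use invariance of area. Nontypical segments cost at most $\Lambda(\epsilon/n)^{10}$. We obtain
$$\gamma_Z(2^{2R})\ge(1-20R^{-1/10})\,\gamma_Z(2^R)-C\epsilon^{-1}e^{-R^{1/10}}.$$
Iterate this with $R,2R,4R,\dots$. The relative losses sum to $O(R^{-1/10})$. Since $R\ge L^{11}$, the additive losses sum to much less than $e^{-R^{1/10}/2}$.

By the subadditive ergodic theorem, $\int_Z\lambda$ is both the limit and the infimum of $\gamma_Z(n)$, in either norm. This proves $3^\circ$.

### 6.2 Initial expansion

We say that *most* points of $\Pi_\iota$ have a property if all but a fraction $o(1)$ have it, uniformly in $\iota$.

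By Proposition 1, an orbit that starts in $\Pi_\iota$ and is $\mu^{c_0}$-regular for $n\le\mu^{-c_0/2}$ periods stays in $\Pi_{\iota/2}\cup\Pi_\iota\cup\Pi_{2\iota}$. By (4) and invariance of area, the proportion of orbits that fail to be $\kappa$-regular during these periods is $O(n\kappa)$, for $\kappa\ge\mu^{c_0}$.

Consequently, suppose a property holds for most points of every shell. Then Markov's inequality shows that, for most initial points, it holds at a fraction $1-o(1)$ of any prescribed set of times up to $n$. We use this finitely many times. The passage to neighbouring shells is harmless, because $\alpha_1$ and $\alpha_2$ are arbitrary.

Let $m_0$ be a power of two in $[L/\ln L,\,2L/\ln L)$. Put
$$R_1=\lfloor\tfrac12\log_2\ln L\rfloor,\qquad n_1=2^{R_1}m_0\le2L/\sqrt{\ln L}.$$
For any fixed $C_2$, estimate (4) shows that most points of $\Pi_\iota$ have three properties during their first $n_1$ periods.

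- The orbit is $L^{-3}$-regular.
- All $2n_1$ kick coefficients satisfy $|k_i|\ge C_2/L$. The failure probability is $O(n_1/L)$.
- At least $n_1$ of these coefficients satisfy $|k_i|\ge L^{-1/2}$.

By Proposition 1, $DP^{n_1}$ is then a product of factors $\mathsf T(\gamma)\mathsf K(k)$ with $c_1L\le|\gamma|\le CL$, up to end factors. The errors in each factor are smaller than every power of $1/L$. Here the two outer shears on either side of the section combine, since they have the same sign.

Consider the cone $|v_1|\le3|v_2|/(c_1L)$, and take $C_2=20/c_1$. The matrix $\mathsf K(k)$ produces a first component of size at least $\frac12|k||v_2|$. The matrix $\mathsf T(\gamma)$ then maps the vector strictly inside the cone. The second component is multiplied by at least $c_1L|k|/4\ge5$. Hence
$$g(0,n_1)\ge\tfrac13n_1\ln L\qquad\text{for most points of }\Pi_\iota.\tag{13}$$

### 6.3 Three applications of Proposition 3

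On $L^{-3}$-regular periods, Proposition 1 gives $g(t,t+1)\le10\ln L$. On $\mu^{c_0}$-regular periods it gives $g\le CL$ for all pairs of times within the period.

*First application.* Take $\Lambda=10\ln L$, $R=R_1$ and $K=K_1:=\lfloor2^{R_1^{1/5}}\rfloor$. Then $n_2:=2^{K_1}n_1\le L^2$. Mark the $L^{-3}$-regular intervals of length $n_1$ that satisfy (13), and take $V=n_2$. For most points, a fraction $1-o(1)$ of the intervals is marked. So (12) gives
$$g(0,n_2)\ge\tfrac15n_2\ln L\qquad\text{for most points of }\Pi_\iota.$$

*Second application.* Keep $\Lambda$ and $m_0$. Take $R=R_1+K_1$ and $K=K_2:=\lceil(\ln L)^{11}\rceil$. This is allowed, because $K_1$ exceeds every power of $\ln\ln L$. The length $n_3:=2^{K_2}n_2$ is $\epsilon^{-o(1)}$, and most intervals of length $n_2$ are $L^{-3}$-regular.

As before, we obtain a set $E\subset\Pi_\iota$ with $|\Pi_\iota\setminus E|=o(\iota)$ such that every point of $E$ is $\mu^{c_0}$-regular for $n_3$ periods and satisfies
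$$g(0,n_3)\ge\tfrac16n_3\ln L.$$

*Third application.* Now the orbit is allowed to leave the shell. Take $m_0=1$, $\Lambda=CL$, $R=\log_2n_3\ge(\ln L)^{11}$ and $K=\lceil L^{11}\rceil\le2^{R^{1/5}}$. Put $n_4=2^Kn_3$. Mark the intervals of length $n_3$ that start in $E$. Let $V$ be the number of visits to $\{\iota/4\le I\le8\iota\}$.

For any invariant set $Z$, invariance of area gives
$$\int_ZG\ge\tfrac16n_4|Z\cap E|\ln L,\qquad\int_ZV\le Cn_4\iota.$$
Since $\Lambda e^{-R^{1/10}}\to0$, integrating (12) yields
$$\gamma_Z(n_4)\ge\tfrac17|Z\cap E|\ln L-o(\iota).$$
Finally $\log_2n_4\ge L^{11}$, so part $3^\circ$ gives
$$\int_Z\lambda\,dz\ge\tfrac18|Z\cap E|\ln L-o(\iota).\tag{14}$$

### 6.4 Parts $1^\circ$ and $2^\circ$

Choose $\alpha_1<\alpha<\alpha_2<1$, and take $Z=\{z\in\mathcal D:\lambda(z)\le\epsilon\}$. The left side of (14) is at most $\epsilon|B|=o(\iota)$. Hence $|Z\cap\Pi_\iota|=o(\iota)$, uniformly in $\iota$.

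Near the origin $I\asymp x^2+y^2$. So $U_\alpha$ is covered by dyadic shells with $\epsilon^{\alpha_2}\le\iota\le C\epsilon^\alpha$, apart from a set of area $O(\epsilon^{\alpha_2})$. Summing over the shells proves $1^\circ$.

Taking $Z=\mathcal D$ and $\iota=\epsilon^\alpha$ in (14) gives $\int_{\mathcal D}\lambda\ge C^{-1}\epsilon^\alpha\ln L$. We now use Pesin's theorems [14] for a smooth area-preserving surface diffeomorphism. The entropy of normalized area equals the mean of $\lambda$. The set $\{\lambda>0\}$ is, modulo a null set, a countable union of ergodic components of positive area, each Bernoulli up to a finite period. This proves $2^\circ$. ∎

## 7. Future work

Three questions remain open. The first is whether the perturbation can be dispensed with. By Sections 5 and 6, it would suffice to verify that $\xi=0$ is admissible.

The second is whether one ergodic component dominates, and how far its orbits drift from the slow manifold.

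The third is whether the chaotic set has area bounded below independently of $\epsilon$, as the islands do. Proposition 3 needs expansion for a time comparable to $L/\ln L$ at least. Our elementary starting estimate (13) supplies this only where the twist is of order $L$.

## Appendix A. Proof of Lemma 2

We treat the forward half loop; the backward one is identical. Shift time so that the solution starts on $\Sigma$ at time $0$, with slow phase $s$. Regard it as a function of the parameters $\ln|h|$, $s$ and $\mu'\in[0,\mu]$, where
$$\ddot x=F(s+\mu't)x-2x^3.$$
Consider $0\le t\le\frac12T+1$, and put $\mathcal W(t)=|h|^{1/2}e^{\nu t}$. On this interval $\mathcal W\le C$ and $t\le CL$.

For $\mu'=0$ we have $|x|+|y|\le C\mathcal W$. As long as twice this bound holds,
$$\int|F(s+\mu't)-6x^2-\nu^2|\,dt\le C.$$
The fundamental matrix of the variational equation from $t'$ to $t$ is therefore bounded by $Ce^{\nu|t-t'|}$.

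The first derivatives of the solution with respect to the three parameters solve the inhomogeneous variational equation. Their initial data are $O(|h|^{1/2})$, and the forcing is $O^*(\mathcal W)$. Hence these derivatives are $O^*(\mathcal W)$. In particular the solution differs from the frozen one by $O^*(\mu\mathcal W)$, so the assumed bound persists for all $\mu'\le\mu$. The equations for the second derivatives again have forcing $O^*(\mathcal W)$, because $\mathcal W\le C$. So the second derivatives are also $O^*(\mathcal W)$.

The frozen solution meets $\Sigma'$ at time $T/2$, uniformly transversally. By the implicit function theorem, the hitting time $t^+$ and the integral
$$\mathcal Q=\int_0^{t^+}\tfrac12F'(s+\mu't)\,x^2\,dt$$
have first and second parameter derivatives $O^*(1)$. At $\mu'=0$ they equal $\frac12T$ and $\frac12\partial_sI$, respectively. Thus at $\mu'=\mu$ they differ from these values by $O^*(\mu)$, also after applying $h\partial_h$ or $\partial_s$.

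Finally, $\dot h=-\frac12\mu F'x^2$ gives $k^+=k-\mathcal Q$. ∎
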